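\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, stmaryrd}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Dg}{\mathrm{Diag}}
\newcommand{\wX}{\widetilde X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\qn}[1]{\llbracket #1\rrbracket}

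\begin{document}
\title[Novikov--Shubin invariants of linear coverings]{Novikov--Shubin invariants of linear coverings of projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all the Novikov--Shubin invariants of a Galois covering of a smooth complex projective variety are positive if the covering group is linear over $\C$. This settles the positivity conjecture of Lott and L\"uck for these coverings. For general closed manifolds the conjecture is false, even with linear covering groups. We also obtain L\"uck approximation with a power saving, for Betti and Hodge numbers. Both results come from the construction of a compactly supported cycle which induces the dual Lefschetz operator on $L^2$ harmonic forms.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a closed Riemannian manifold and $\wX\to X$ a connected Galois covering with group $\Gamma$. Denote by $\Pi_\lambda$ the spectral projector for the interval $[0,\lambda]$ of the Hodge Laplacian $\Delta$ on $L^2$ forms on $\wX$. The {\em spectral density function} in degree $k$ is the von Neumann trace
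$$F_k(\lambda):=\Tr_\Gamma\big(\Pi_\lambda\text{ on $k$-forms}\big).$$
Its value at $0$ is the $L^2$-Betti number $b^{(2)}_k$, and its behaviour near $0$ is measured by the {\em Novikov--Shubin invariant}
$$\alpha_k:=\liminf_{\lambda\to0^+}\frac{\log(F_k(\lambda)-F_k(0))}{\log\lambda}\in[0,\infty].$$
These numbers do not depend on the metric and are homotopy invariants \cite{GSh91}. Positivity of $\alpha_k$ means that the heat trace $\Tr_\Gamma e^{-t\Delta}$ on $k$-forms converges to $b_k^{(2)}$ at a polynomial rate. We refer to \cite{Lu02} for the general theory.

Lott and L\"uck conjectured that the Novikov--Shubin invariants are always positive \cite[Conjecture 7.1]{LL95}. This holds if $\Gamma$ is virtually abelian \cite{Lo92} or virtually free \cite{Sa03}, and for universal coverings of locally symmetric spaces \cite{Ol02}. The conjecture was disproved in general by Grabowski \cite{Gra15}, and by work of Kotowski and Vir\'ag \cite{KV17} it already fails for lattices in Sol, which are linear groups. For a general linear group one has the logarithmic bound $F_k(\lambda)-F_k(0)=O(1/|\log\lambda|)$ of \cite{Lu94}.

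This paper deals with the case where $X$ is a smooth projective variety. Gromov \cite{Gro91} proved that there is a spectral gap if the K\"ahler form has a bounded primitive on $\wX$. His method was extended to variations of Hodge structure in \cite{Ey97}, and gives vanishing theorems for primitives of linear growth \cite{CX01}, \cite{JZ00}. For varieties with a generically large linear representation, Deng and Wang \cite{DW24} proved that there are no nonzero $L^2$ holomorphic forms below the top degree on the universal covering. We make no assumption on the geometry of $X$ and we treat all degrees:

\begin{thm}\label{main}
Let $X$ be a smooth complex projective variety and $\wX\to X$ a connected Galois covering whose group $\Gamma$ is isomorphic to a subgroup of $\GL_N(\C)$. There exist $C,\alpha>0$ such that
$$F_k(\lambda)-F_k(0)\le C\lambda^\alpha$$
for all $k$ and all $\lambda\in[0,1]$. In particular, all the Novikov--Shubin invariants of the covering are positive.
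\end{thm}

The theorem applies to the universal covering of every smooth projective variety with linear fundamental group, and to the monodromy covering of every complex local system, semisimple or not. The covering may contain compact subvarieties of positive dimension, and its $L^2$-Betti numbers may be nonzero in many degrees.

We then consider finite coverings. By \cite{Lu94}, their normalized Betti numbers converge to the $L^2$-Betti numbers along exhausting normal towers. Clair and Whyte \cite{CW03} showed that positivity of $\alpha_k$ gives polynomial upper bounds for the Betti numbers when $b_k^{(2)}=0$. We obtain a two-sided estimate, with no vanishing assumption. Fix a word metric on $\Gamma$ and let $h^{p,q}_{(2)}$ be the $\Gamma$-dimension of the space of $L^2$ harmonic $(p,q)$-forms on $\wX$.

\begin{thm}\label{approx}
In the situation of Theorem \ref{main}, there exist $C,\alpha>0$ with the following property. If $r\ge1$ and $\Gamma'\subset\Gamma$ is a normal subgroup of finite index with no nontrivial element of length at most $r$, then for all $p,q$
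$$\left|\frac{h^{p,q}(\wX/\Gamma')}{[\Gamma:\Gamma']}-h^{p,q}_{(2)}\right|\le Cr^{-\alpha}.$$
Consequently the same kind of estimate holds for the Betti numbers.
\end{thm}

The proofs take place on the manifold $Z:=(\wX\times\wX)/\Gamma$, which carries the kernels of $\Gamma$-equivariant operators. The structural result behind them is the following:

\begin{thm}\label{lambda}
In the situation of Theorem \ref{main}, fix a Hodge metric on $X$. There is a closed form with compact support on $Z$ which induces the dual Lefschetz operator $\Lambda$ on the $L^2$ harmonic forms of $\wX$.
\end{thm}

The operator defined by this form commutes with $d$. We show that it agrees with $\Lambda$ on the range of $\Pi_\lambda$, up to a power of $\lambda$ in Hilbert--Schmidt norm. Since the commutator of $\Lambda$ with the Lefschetz operator counts the degree, and $d$ changes the degree, there is little room for small nonzero spectrum.

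Linearity of $\Gamma$ is used only in Section \ref{sec_wells}, to construct certain quasi-plurisubharmonic functions on $Z$. The use of harmonic maps to symmetric spaces and buildings for such purposes comes from the work on the Shafarevich conjecture \cite{Ey04}, \cite{EKPR12}. In Section \ref{sec_poles} these functions are turned into potentials with large logarithmic poles and polynomial bounds. Section \ref{sec_var} controls $L^2$ norms when such a potential is added to the K\"ahler form. Its first lemma is modelled on Schmid's bound for the Hodge norm of a monodromy invariant class \cite{Sc73}. Positivity along the diagonal is also combined with a variation of Hodge norms, in order to bound the cohomology of compact varieties, in \cite{Xu26} and in earlier work cited there. In Section \ref{sec_cycles} we deduce that an intersection form on compact cycles is nondegenerate, in analogy with the intersection forms of de Cataldo and Migliorini \cite{dCM05}. The three theorems are proved in Section \ref{sec_spec}.

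Our exponent $\alpha$ is not explicit. We do not address the rationality of the $\alpha_k$, which was also conjectured in \cite{LL95}.

\medskip
\paragraph{\bf Notation} From now on $X$ and $\Gamma$ are as in Theorem \ref{main} and $n=\dim X$. The theorems are trivial for finite $\Gamma$, so we assume that $\Gamma$ is infinite. We fix a K\"ahler form on $X$ in the class of an ample line bundle. The manifold $Z$ is a connected noncompact covering of $X\times X$, with projections $p_1,p_2$ to $X$ and K\"ahler form $\omega=\omega_1+\omega_2$. Its points are written $[x,y]$, and $\Dg\cong X$ is the image of the diagonal of $\wX\times\wX$. Compact analytic subsets of $Z$ are finite over $X\times X$, hence projective. On any complete K\"ahler manifold, $L,\Lambda,\Delta,\Pi_\lambda$ have their usual meaning; recall that $\Delta$ commutes with $L,\Lambda,d,d^c$ and with the decomposition into types. We abbreviate ``plurisubharmonic'' to ``psh''. The letter $C$ denotes a positive constant which may change from line to line.

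We fix an even Schwartz function $f$ which is the Fourier transform of a smooth probability density supported in $[-1,1]$. Thus $f(0)=1$, $|f|\le1$, and $f\ge1/2$ on $[0,1]$. The operator $f(s\sqrt\Delta)$ is smoothing and has propagation at most $s$ \cite{CGT82}.

\section{Plurisubharmonic wells}\label{sec_wells}

\subsection{Confining functions}

\begin{defi}
Let $u:Z\to[0,\infty)$ be a continuous function vanishing on $\Dg$. We say that $u$ is {\em confining} if there is a constant $C$ such that, for every $K\ge2$, there exists a $K^C$-Lipschitz function $w:Z\to[0,K^C]$ with
$$dd^cw\ge-\omega,\qquad w=0\text{ on }\Dg,\qquad w\ge K\text{ on }\{u\ge1/K\}.$$
We call $w$ a {\em $K$-well} for $u$.
\end{defi}

It is enough to construct wells for large $K$. The maximum of finitely many confining functions is confining. In this section we prove:

\begin{prop}\label{wells}
There is a confining function $u$ such that $\{u\le1\}$ is compact.
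\end{prop}

Fix a compact set $Q\subset\wX$ such that the translates of its interior cover $\wX$, and put
$$\Gamma(u):=\{\gamma\in\Gamma: u([x,\gamma y])\le1\text{ for some }x,y\in Q\}.$$
We have to make $\Gamma(u)$ finite. We will bound its matrix entries at one absolute value at a time.

\begin{lem}\label{trunc}
Let $O\subset Z$ be open and let $v:O\to[0,\infty)$ be locally Lipschitz, with $|dv|\le C_1$ and $dd^cv\ge-\epsilon\omega$, $\epsilon\ge0$. Let $P\ge1$ satisfy $P\epsilon\le1/2$. There is a function $w:O\to[0,CP^2]$, vanishing where $v$ does, such that
$$|dw|\le CP,\qquad dd^cw\ge-\omega,\qquad w\ge \tfrac12P\min(v,1).$$
Here $C$ depends only on $C_1$. In particular, a nonnegative Lipschitz psh function on $Z$ which vanishes on $\Dg$ is confining.
\end{lem}
\begin{proof}
For $T\ge 1$, let $\chi(t)=t-t^2/(2T)$ if $t\le T$ and $\chi(t)=T/2$ if $t\ge T$. Then $dd^c\chi(v)\ge-\epsilon\omega-T^{-1}dv\wedge d^cv$. Take for $T$ a large multiple of $P$ and put $w=P\chi(v)$. For the last assertion take $P=2K^2$.
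\end{proof}

\subsection{Complex representations}

\begin{lem}\label{arch}
For every representation $\rho:\Gamma\to\GL_N(\C)$ there is a confining function $u$ such that $\rho(\Gamma(u))$ is bounded.
\end{lem}
\begin{proof}
After adding the character $(\det\rho)^{-1}$ we may assume that $\det\rho=1$. Choose a composition series of the flat bundle on $X$ defined by $\rho$, and a smooth splitting $V=\bigoplus V^i$. The connection is $D+\eta$, where $D$ is the direct sum of the irreducible connections, $\eta=\sum_{k\ge1}\eta_k$, and $\eta_k$ maps $V^i$ to $V^{i+k}$. By \cite{Co88} each $V^i$ has a harmonic metric. Write $D=\nabla+\Psi$, with $\nabla$ unitary and $\Psi$ self-adjoint, and put $D^c=(\nabla-\Psi)^{0,1}-(\nabla-\Psi)^{1,0}$. The operators $D$ and $D^c$ anticommute, and a $D$-closed $D^c$-exact form with values in a harmonic bundle on $X$ is $D^cD$-exact \cite[\S2]{Si92}.

As in \cite[\S3]{Si92}, we may assume that $D^c\eta=0$. Indeed, suppose that $D^c\eta_j=0$ for $j<k$. Then $D\eta_k=-\sum_{i+j=k}\eta_i\wedge\eta_j$ is $D^c$-closed, so $D^c\eta_k=D^cDh$ for an endomorphism $h$ of degree $k$. The gauge transformation $1+h$ replaces $\eta_k$ by $\eta_k-Dh$ and does not change the lower terms.

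Consider on $Z$ the graded harmonic bundle $\mathrm{Hom}(p_2^*V,p_1^*V)$, for which we keep the notation $D=\nabla+\Psi$. The connection induced by $D+\eta$ is $D+\xi$, where $\xi=\sum_{k\ge1}\xi_k$ and $D^c\xi=0$. The forms $\xi$ and $\Psi$ are bounded. The identity of $\C^N$ defines a section $g=\sum_{k\ge0}g_k$ which is flat for $D+\xi$, that is,
\begin{equation}\label{flat}
Dg_k=-\sum_{j<k}\xi_{k-j}g_j.
\end{equation}
The harmonic metric on the trivial flat bundle $\det V$ is constant. Hence $|\det g_0|=1$ and $|g_0|^2\ge N$. Set
$$u_k:=(|g_0|^2-N)+|g_1|^2+\dots+|g_k|^2.$$
These functions vanish on $\Dg$. A bound for $|g|$ at $[x,\gamma y]$ with $x,y\in Q$ gives a bound for $\rho(\gamma)$. It is therefore enough to prove, by induction on $k$, that $u_k$ is confining.

We estimate Levi forms by restricting to a holomorphic disc, with real coordinates $t_1,t_2$ and Laplacian $\Delta_0=\partial_1^2+\partial_2^2$, at a point where the disc has unit speed. Harmonic metrics remain harmonic on the disc, so $\sum_a\nabla_a\Psi_a=0$. The equation $D^c\xi=0$ becomes $\sum_a(\nabla_a-\Psi_a)\xi_a=0$. For a section $\sigma$ put
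$$\square\sigma:=\sum_a(\nabla_a-\Psi_a)D_a\sigma=\sum_a(\nabla_a^2-\Psi_a^2)\sigma.$$
Then
\begin{equation}\label{bochner}
\tfrac12\Delta_0|\sigma|^2=|\nabla\sigma|^2+|\Psi\sigma|^2+\mathrm{Re}\langle\square\sigma,\sigma\rangle.
\end{equation}
Where $r:=|\sigma|$ is nonzero we have $|dr|\le|\nabla\sigma|$, and hence
\begin{equation}\label{kato}
\Delta_0r\ge|\Psi\sigma|^2/r-|\square\sigma|,\qquad|dr|\le|\Psi\sigma|+|D\sigma|.
\end{equation}
In particular $\log|\sigma|$ is psh and Lipschitz if $\sigma$ is nonzero and $D$-flat. So Lemma \ref{trunc} applies to $\log(|g_0|^2/N)$ and shows that $u_0$ is confining.

Let $k\ge1$. Let $K$ be large, $P=K^4$ and $O=\{u_{k-1}<P^{-4}\}$. By (\ref{flat}), the forms $Dg_j$ with $j\le k$ are bounded on $O$, uniformly in $K$. So is the function $e:=\sum_{j<k}(|\nabla g_j|^2+|\Psi g_j|^2)$. Differentiating (\ref{flat}) gives $\square g_0=0$ and $|\square g_j|\le C\sqrt e$ for $j\le k$. Since $|g_j|\le P^{-2}$ on $O$ for $1\le j<k$, formula (\ref{bochner}) yields
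$$\Delta_0u_{k-1}\ge2e-CP^{-2}\quad\text{on }O.$$
Now let $r=|g_k|$ and $\ell=\operatorname{arcsinh}(r/P)$. By (\ref{kato}) and Cauchy--Schwarz,
$$|dr|^2\le(P^2+r^2)\big(|\Psi g_k|^2/r^2+|Dg_k|^2/P^2\big).$$
It follows that on $O$ we have $|d\ell|\le C$ and
$$\Delta_0\ell=\frac{1}{\sqrt{P^2+r^2}}\Big(\Delta_0r-\frac{r|dr|^2}{P^2+r^2}\Big)\ge-\frac{|Dg_k|^2}{P^2}-\frac{|\square g_k|}{P}\ge-\frac C{P^2}-\frac{C\sqrt e}{P}.$$
The last lower bound holds across $\{r=0\}$ in the sense of distributions, since $\ell$ is the limit of $\max(\ell,\epsilon)$ as $\epsilon\to0^+$. Adding the two estimates, we find that $v:=\ell+u_{k-1}$ satisfies $dd^cv\ge-CP^{-2}\omega$ and $|dv|\le C$ on $O$.

Apply Lemma \ref{trunc} to $v$, with $P^{3/2}$ in place of $P$, and call the resulting function $w_1$. At points of $O$ where $|g_k|^2\ge1/(2K)$ we have $w_1\ge\sqrt P/(4\sqrt K)\ge K$. Let $w'$ be a $K'$-well for $u_{k-1}$, with $K'=\max(2P^4,1+\sup w_1)$. Define $w=\max(w_1,w')$ on $O$ and $w=w'$ elsewhere. Then $w=w'$ on $\{u_{k-1}\ge1/K'\}$, which is a neighbourhood of $Z\setminus O$. If $u_k\ge1/K$ at a point, then either $u_{k-1}\ge1/K'$, or the point lies in $O$ and $|g_k|^2\ge1/(2K)$. Hence $w$ is a $K$-well for $u_k$.
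\end{proof}

\subsection{Non-archimedean representations}
Let $\Bbbk$ be a field with a non-archimedean absolute value and let $W$ be a finite dimensional representation of $\Gamma^2=\Gamma\times\Gamma$ over $\Bbbk$.

\begin{defi}
A {\em psh norm} on $W$ is a family of ultrametric norms $\|\cdot\|_z$, $z\in\wX^2$, each equivalent to the maximum norm in a basis, such that:
\begin{enumerate}
\item $\|\gamma\sigma\|_{\gamma z}=\|\sigma\|_z$ for all $\gamma\in\Gamma^2$ and $\sigma\in W$;
\item the functions $z\mapsto\log\|\sigma\|_z$, $\sigma\ne0$, are psh and have a common Lipschitz constant.
\end{enumerate}
\end{defi}

\begin{lem}\label{ext}
If the graded pieces of an invariant filtration of $W$ have psh norms, then so does $W$.
\end{lem}
\begin{proof}
Choose a splitting $W=\bigoplus W_j$ such that the filtration is given by the subspaces $\bigoplus_{j\ge i}W_j$. For $z\in Q^2$ and small $\epsilon>0$, put $\|\sigma\|_z=\max_j\epsilon^j\|\sigma_j\|_z$. Only finitely many $\gamma$ satisfy $\gamma Q^2\cap Q^2\neq\emptyset$. Write each of them as $\gamma^{\mathrm{gr}}+\nu$, where $\nu$ raises the degree. If $z$ and $\gamma z$ lie in $Q^2$, then $\|\gamma^{\mathrm{gr}}\sigma\|_{\gamma z}=\|\sigma\|_z$ and $\|\nu\sigma\|_{\gamma z}\le C\epsilon\|\sigma\|_z$. When $C\epsilon<1$ the ultrametric inequality gives $\|\gamma\sigma\|_{\gamma z}=\|\sigma\|_z$. So the family extends equivariantly to $\wX^2$. Condition (2) can be checked on the interior of $Q^2$, where it is clear.
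\end{proof}

\begin{lem}\label{irr}
The representation $W$ has a psh norm in each of the following cases.
\begin{enumerate}
\item $W$ is irreducible and $\Bbbk$ is a finite extension of $\Q_p$.
\item $W$ is absolutely irreducible, and there are embeddings $\iota_i:\Bbbk\to\C$ and positive numbers $\epsilon_i\to0$ such that $|\iota_i(a)|^{\epsilon_i}\to|a|$ for all $a\in\Bbbk$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The space of norms on $W$ is the product of $\R$ and the Bruhat--Tits building of $\mathrm{PGL}(W)$. The group acts on $\R$ by translations, and integration of a harmonic $1$-form on $X^2$ gives an equivariant pluriharmonic function. By irreducibility there is no fixed point at infinity of the building, so there is an equivariant harmonic map to it \cite{GSc92}, \cite{KS97}. By \cite{GSc92} this map is Lipschitz, and outside a closed set of Hausdorff codimension at least two it is locally a pluriharmonic map to an apartment. Thus $\log\|\sigma\|_z$ is Lipschitz, uniformly in $\sigma$, and outside that set it is locally a maximum of pluriharmonic functions. A closed set whose Hausdorff measure in codimension one is zero is removable for Lipschitz psh functions. Hence $\log\|\sigma\|_z$ is psh.

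(2) Fix a basis of $W$ and let $h_i$ be a harmonic metric on $W\otimes_{\iota_i}\C$, viewed as an equivariant map from $\wX^2$ to the space of Hermitian norms. A fixed finite set of generators moves the standard norm by $O(1/\epsilon_i)$. Geodesic interpolation over a triangulation gives an equivariant map with Lipschitz constant $O(1/\epsilon_i)$. Since $h_i$ minimizes the energy, the Bochner estimate of \cite{ES64} shows that its Lipschitz constant is $O(1/\epsilon_i)$ as well.

Fix $z_0\in\wX^2$. Each element of $\Gamma^2$ has operator norm $e^{O(1/\epsilon_i)}$ for $h_i(z_0)$. By Burnside's theorem the elementary matrices are $\Bbbk$-linear combinations of group elements, so they satisfy the same upper bound. Rescale $h_i$ so that the first basis vector has norm one at $z_0$. Then $h_i(z_0)$ agrees with the standard norm up to a factor $e^{O(1/\epsilon_i)}$. Define $\|\sigma\|_z$ as the limit of $|\iota_i(\sigma)|_{h_i(z)}^{\epsilon_i}$ along a nonprincipal ultrafilter. This is an equivariant family of norms equivalent to the maximum norm, and it is ultrametric because $2^{\epsilon_i}\to1$. The functions $\epsilon_i\log|\iota_i(\sigma)|_{h_i}$ are uniformly Lipschitz, and psh by (\ref{kato}). So their limit has the same properties.
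\end{proof}

\begin{proof}[Proof of Proposition \ref{wells}]
Given $\rho:\Gamma\to\GL_N(\Bbbk)$, let $\Gamma^2$ act on $W=M_N(\Bbbk)$ by $(\gamma,\gamma')\sigma=\rho(\gamma)\sigma\rho(\gamma')^{-1}$. Suppose that $W$ has a psh norm. The function $\log\|1\|_{(x,y)}$ descends to $Z$. If $c$ is its maximum on $\Dg$, then $u=\max(\log\|1\|-c,0)$ is confining by Lemma \ref{trunc}. Since $\|1\|_{(x,\gamma y)}=\|\rho(\gamma)\|_{(x,y)}$, the set $\rho(\Gamma(u))$ is bounded.

The group $\Gamma$ is finitely generated, so $\Gamma\subset\GL_N(A)$ for a finitely generated ring $A\subset\C$, with fraction field $\Bbbk$. After enlarging $A$, we may assume that the composition factors of $M_N(\Bbbk)$ are absolutely irreducible and that $S=\operatorname{Spec}(A\otimes\Q)$ is smooth. Let $\overline S$ be a smooth projective compactification over $\Q$. Each boundary divisor defines a valuation of $\Bbbk$, with a uniformizer $t$. Choose a complex point of the divisor which is generic over $\Q$, and approach it by complex points of $S$ which are generic over $\Q$. These are embeddings $\iota_i:\Bbbk\to\C$, and they satisfy the condition of Lemma \ref{irr}(2) with $\epsilon_i=-1/\log|\iota_i(t)|$.

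By Lemmas \ref{ext} and \ref{irr} we obtain a confining function $u'$ such that the entries of the elements of $\Gamma(u')$ have poles of bounded order along $\overline S\setminus S$. These entries therefore lie in a finite dimensional $\Q$-subspace $E\subset A\otimes\Q$.

Choose finitely many closed points of $S$ such that evaluation at them is injective on $E$. Each gives a homomorphism from $A$ to a number field, whose image is integral outside finitely many places. Apply Lemma \ref{arch} at the archimedean places, and Lemmas \ref{ext} and \ref{irr}(1) at the finitely many exceptional places. Let $u$ be the maximum of $u'$ and of the functions so obtained. A subset of a number field which is bounded at all places, and integral outside a fixed finite set of places, is finite. Hence $\Gamma(u)$ is finite.
\end{proof}

\section{Logarithmic poles along compact analytic sets}\label{sec_poles}

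Fix $u$ as in Proposition \ref{wells} and let $\cK:=\{u\le1\}$.

\begin{defi}
An {\em admissible set} is a connected compact analytic subset of $Z$ which contains $\Dg$.
\end{defi}

\begin{prop}\label{poles}
Let $\cC$ be an admissible set. There is a constant $C$ such that, for every integer $R\ge2$, there exist an open set $V_R$ with $\cC\subset V_R\subset\cK$ and a function $\varphi_R:Z\to[-\infty,C]$ with the following properties.
\begin{enumerate}
\item We have $dd^c\varphi_R\ge-\omega/4$. The polar set $\{\varphi_R=-\infty\}$ is analytic, and $\max(\varphi_R,t)$ is Lipschitz for every $t\in\R$.
\item If $\dist(z,\cC)\le1/C$, then $\varphi_R(z)\le C+C^{-1}R\log(C\dist(z,\cC))$.
\item We have $\varphi_R\ge-R^C$ on $\partial V_R$.
\end{enumerate}
In particular, every admissible set is contained in $\cK$.
\end{prop}
\begin{proof}
Let $\cL$ be a Hermitian line bundle, pulled back from $X\times X$, whose curvature is a large multiple of $\omega$. Its holomorphic sections satisfy $dd^c\log|s|^2\ge-C_0\omega$ for some $C_0$. We use the following standard consequence of the Ohsawa--Takegoshi theorem on a ball \cite{OT87} and of H\"ormander's estimate on the complete manifold $Z$ \cite[Ch. VIII]{De}. For every bounded continuous function $w$ with $dd^cw\ge-\omega$ and every $z\in Z$, there is a holomorphic section $s$ of $\cL$ with
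\begin{equation}\label{OT}
|s(z)|^2=e^{w(z)},\qquad\int_Z|s|^2e^{-w}\le C,
\end{equation}
where $C$ does not depend on $w$ or $z$.

Let $\cI$ be the ideal of $\cC$ and let $\cS$ be the space of $L^2$ holomorphic sections of $\cI^R\cL$. Put
$$\varphi_R(z)=\frac1{4C_0}\log\sup\{|s(z)|^2: s\in\cS,\ \|s\|\le1\}.$$
Properties (1) and (2) follow from the Cauchy estimates and the Schwarz lemma, once we know that $\cS\ne0$. This will be part of the proof of (3).

The codimension of $\cS$ in the space of all $L^2$ holomorphic sections is at most $\sum_{j<R}h^0(\cC,\cL\otimes\cI^j/\cI^{j+1})$. This grows polynomially in $R$, because $\cC$ is projective and $\bigoplus\cI^j/\cI^{j+1}$ is a finitely generated algebra. Choose an upper bound $J\le R^C$ for the codimension, which is larger than a constant to be specified. Let $K=(J+2)^3$, let $w$ be a $K$-well for $u$, and put $t_i=iK/(J+2)$ for $1\le i\le J+1$. The level sets $\{w=t_i\}$ are nonempty, since $Z$ is connected and noncompact.

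Take arbitrary points $z_i\in\{w=t_i\}$. Let $s_i$ be given by (\ref{OT}) for the point $z_i$ and the weight $t_iw/K$. The mean value inequality, on balls of radius $K^{-C}$ where $w$ oscillates by at most one, gives $|s_i|^2\le K^Ce^{t_iw/K}$ everywhere. In unit frames at the $z_j$, consider the numbers
$$m_{ij}=e^{-(t_i^2+t_j^2)/(4K)}s_i(z_j).$$
Then $|m_{ii}|=1$, and for $i\ne j$
$$|m_{ij}|^2\le K^Ce^{-(t_i-t_j)^2/(2K)}\le(J+2)^{3C}e^{-(J+2)/2}.$$
We take $J$ so large that this gives $|m_{ij}|\le1/(2J)$. Since there are $J+1$ sections, some combination $s=\sum c_ie^{-t_i^2/(4K)}s_i$ with $\max|c_i|=1$ lies in $\cS$. If $|c_j|=1$, then $|s(z_j)|\ge1/2$, while $\|s\|^2\le C(J+1)^2e^{\sup w}$. Hence $\varphi_R(z_j)\ge-R^C$, with $C$ independent of the points $z_i$.

As the points were arbitrary, there is an index $i$ such that $\varphi_R\ge-R^C$ on the whole level set $\{w=t_i\}$. Put $V_R=\{w<t_i\}$. It is contained in $\cK$ because $t_i<K$. The connected set $\cC$ contains $\Dg$ and lies in the polar set, so it does not meet $\{w=t_i\}$ and is contained in $V_R$.
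\end{proof}

\section{Variation of the K\"ahler metric}\label{sec_var}

In this section $(M,\omega)$ is a complete K\"ahler manifold of bounded geometry and of dimension $m$. We consider a smooth bounded real function $\psi$, with bounded first and second derivatives, such that
$$\Omega:=\omega+dd^c\psi\ge\omega/2.$$
The metrics $\omega_t=\omega+t\,dd^c\psi$, $0\le t\le1$, are complete and have the same $L^2$ forms. We write $\|\cdot\|_t$ for their norms and $\|\cdot\|_\Omega=\|\cdot\|_1$. It is essential that the estimates below do not involve the size of the derivatives of $\psi$.

\subsection{Norms of primitives}
For an $L^2$ form $\tau$, let $\qn\tau_t$ be its distance, for $\|\cdot\|_t$, from the space of closed $L^2$ forms. This is the smallest norm of a primitive of $d\tau$.

\begin{lem}\label{convex}
There is a constant $C$, depending only on $m$, such that every $L^2$ form $\tau$ with $d^c\tau=0$ satisfies
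$$\qn\tau_1^2\le C\Big(\qn\tau_0^2+\int_0^1t\,\qn{dd^c\psi\wedge\tau}_t^2\,dt\Big).$$
\end{lem}
\begin{proof}
Let $\cM=\ker d^c/(\ker d^c\cap\ker d)$, the kernels being taken in $L^2$. For the metric $\omega_t$, the projection onto $(\ker d)^\perp$ is the strong limit of $d^*d(\Delta+\epsilon)^{-1}$ as $\epsilon\to0^+$. By the K\"ahler identities it preserves $\ker d^c$. Thus $\qn\cdot_t$ is a Hilbert norm on $\cM$, with inner product $g_t$, and $(\cM,g_t)$ is identified with $\cS_t:=\ker d^c\cap(\ker d)^\perp$.

The space $\cS_t$ consists of the forms which are killed by $d^c$ and $d^*$ and are orthogonal to the harmonic forms. The identities $[L_t,d^*]=\pm d^c$ and $[\Lambda_t,d^c]=\pm d^*$ show that it is stable under $L_t$ and $\Lambda_t$. Let $\Theta$ be multiplication by $dd^c\psi$. It acts on $\cM$, and under our identification this action is the compression of $\Theta$ to $\cS_t$. On $\cM$ we have $L_t=L_0+t\Theta$, and $\Lambda_t$ is the $g_t$-adjoint of $L_t$.

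Diagonalizing $dd^c\psi$ with respect to $\omega_t$ at each point, one checks the following identities on forms:
$$\frac d{dt}\langle\sigma,\sigma'\rangle_t=-\langle[\Theta,\Lambda_t]\sigma,\sigma'\rangle_t,\qquad[[\Theta,\Lambda_t],\Lambda_t]=-2\Theta^*.$$
The quotient inner product $g_t$ is smooth in $t$, and its derivative is obtained by evaluating the first formula on representatives in $\cS_t$. Moreover $\Lambda_t$ commutes with the projection onto $\cS_t$. Hence the operator $B_t=[\Theta,\Lambda_t]$ on $\cM$ is $g_t$-self-adjoint and satisfies
$$g_t'(x,y)=-g_t(B_tx,y),\qquad[B_t,\Lambda_t]=-2\Theta^*,$$
where now $\Theta^*$ is the $g_t$-adjoint on $\cM$. Differentiating $g_t(\Lambda_tx,y)=g_t(x,L_ty)$ gives $\Lambda_t'=[B_t,\Lambda_t]+\Theta^*=-\Theta^*$. Therefore $B_t'=-[\Theta,\Theta^*]$.

For $e(t)=\qn\tau_t^2$ we obtain
$$e'=-g_t(B_t\tau,\tau),\qquad e''=\qn{B_t\tau}_t^2+\qn{\Theta^*\tau}_t^2-\qn{\Theta\tau}_t^2.$$
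Let $I$ be any number larger than $\int_0^1t\qn{\Theta\tau}_t^2dt$, and let $h=\log(e+I)$. Since $(e')^2\le e\qn{B_t\tau}_t^2$, we have $h''\ge-\qn{\Theta\tau}_t^2/I$. The eigenvalues of $dd^c\psi$ with respect to $\Omega$ lie in $[-1,1]$, so $h'(1)\le C$. We conclude that
$$h(1)-h(0)=h'(1)-\int_0^1th''(t)\,dt\le C+1.\qedhere$$
\end{proof}

\subsection{Spectral projectors}
By the Hodge--Riemann relations, the norm of a harmonic form depends only on its class and on the K\"ahler class. We need a version of this for the small spectrum. Below, $\Pi_\lambda$ and $\|\cdot\|$ refer to $\omega$.

\begin{lem}\label{compare}
Let $a$ be a smooth closed form with compact support, and suppose that $a=a'+d\tau'$ with $a',\tau'\in L^2$. Let $G\ge2$ be an upper bound for $\sup|\psi|$, $\|a'\|_\Omega$ and $\|\tau'\|_\Omega$. Then
$$\|\Pi_\lambda a\|\le C\|a'\|_\Omega+G^C\lambda^{1/4}\qquad(0\le\lambda\le1),$$
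where $C$ depends only on $(M,\omega)$ and $a$.
\end{lem}
\begin{proof}
We may assume that $\lambda>0$. By the Lefschetz decomposition it suffices to bound $\int a\wedge\omega^r\wedge\sigma$, where $\sigma$ is a primitive form of pure type, of degree $k\le m$ and of norm one, in the range of $\Pi_\lambda$. We write $\approx$ for equality up to $O(G^C\lambda^{1/4})$.

Cover $M$ by small balls $U_j$ of fixed radius, with bounded overlap. The Chern--Levine--Nirenberg inequalities \cite[Ch. III]{De} give
$$\int_{U_j}\Omega^m+\int_{U_j}d\psi\wedge d^c\psi\wedge\Omega^{m-1}\le G^C.$$
If $\beta$ is in the range of $\Pi_1$, elliptic regularity gives $\sum_j\sup_{U_j}|\beta|_\omega^2\le C\|\beta\|^2$. Since $|\beta|_\Omega\le C|\beta|_\omega$ pointwise, it follows that
\begin{equation}\label{cln}
\|\beta\|_\Omega+\|d^c\psi\wedge\beta\|_\Omega\le G^C\|\beta\|.
\end{equation}
We apply this to $\sigma$ and to $d\sigma$, which has norm at most $\sqrt\lambda$. With $S=\sum_{i<r}\Omega^i\wedge\omega^{r-1-i}$, $Y=d^c\psi\wedge S\wedge\sigma$ and $Y'=d^c\psi\wedge S\wedge d\sigma$, we get for every $r$
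\begin{equation}\label{transgr}
(\Omega^r-\omega^r)\wedge\sigma=dY+Y',\qquad\|Y\|_\Omega\le G^C,\quad\|Y'\|_\Omega\le G^C\sqrt\lambda.
\end{equation}

Let $\mu=\sqrt\lambda$, let $\Pi'$ be the spectral projector for $[0,\mu]$ of the Laplacian of $\Omega$, and put $\sigma'=\Pi'\sigma$. For the metric $\Omega$, the operator $h=d^*\Delta^{-1}(1-\Pi')$ has norm at most $\mu^{-1/2}$, and $\sigma-\sigma'=dh\sigma+hd\sigma$. Call a form $T$ {\em almost closed} if $\|T\|_\Omega\le G^C$ and $\|dT\|_\Omega\le G^C\sqrt\lambda$. The forms $a,\sigma,\sigma'$, their conjugates, and their products with powers of $\Omega$ are almost closed. Integration by parts is valid by completeness, and for almost closed $T$ it gives
\begin{equation}\label{swap}
\int T\wedge\omega^r\wedge\sigma\approx\int T\wedge\Omega^r\wedge\sigma\approx\int T\wedge\Omega^r\wedge\sigma'.
\end{equation}
In particular
$$\int a\wedge\omega^r\wedge\sigma\approx\int a\wedge\Omega^r\wedge\sigma'\approx\int a'\wedge\Omega^r\wedge\sigma'.$$

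It remains to show that $\|\sigma'\|_\Omega^2\approx1$. Since $\omega^{m-k+1}\wedge\sigma=0$, formula (\ref{transgr}) gives $\Omega^{m-k+1}\wedge\sigma'=d\Pi'Y+\Pi'Y'$, which has norm at most $G^C\lambda^{1/4}$. So the non-primitive part of $\sigma'$ with respect to $\Omega$ has norm at most $G^C\lambda^{1/4}$. The form $\sigma'$ has the same type as $\sigma$. With the constant $c$ of the Hodge--Riemann relations for this type, two applications of (\ref{swap}) give
$$\|\sigma'\|_\Omega^2\approx c\int\sigma'\wedge\overline{\sigma'}\wedge\Omega^{m-k}\approx c\int\sigma\wedge\overline\sigma\wedge\omega^{m-k}=1.\qedhere$$
\end{proof}

\section{Compact cycles}\label{sec_cycles}

For an admissible set $\cC$, let $\cA(\cC)\subset H^\bullet_c(Z,\C)$ be the span of the Gysin images $\iota_*x$, where $W$ is a projective manifold, $\iota:W\to Z$ is a holomorphic map with image in $\cC$, and $x\in H^\bullet(W,\C)$. Let $\cA$ be the union of the $\cA(\cC)$. It is a graded subspace, stable under multiplication by $\omega_1$ and $\omega_2$. It is finite dimensional, because all admissible sets lie in the compact set $\cK$. By a {\em cycle in $\cA$} we mean a smooth closed form with compact support whose class lies in $\cA$, and similarly for $\cA(\cC)$.

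\subsection{The main estimate}
Fix an admissible set $\cC$ and the functions $\varphi_R$ of Proposition \ref{poles}.

\begin{prop}\label{estimate}
Let $a$ be a cycle in $\cA(\cC)$, and let $\cK'\subset Z$ be a compact set on a neighbourhood of which $a$ is exact. Let $G\ge R\ge2$, and suppose that $\varphi_R\ge-G$ on the boundary of an open set $V$ with $\cC\subset V\subset\cK'$. Then
$$\|\Pi_\lambda a\|\le CR^{-1/2}+G^{C'}\lambda^{1/8}\qquad(0\le\lambda\le1).$$
The constant $C$ depends only on $a$ and $\cC$, and $C'$ depends only on $a$, $\cC$ and $\cK'$.
\end{prop}
\begin{proof}
We keep this convention on $C$ and $C'$ throughout the proof.

\smallskip
{\em Step 1: resolution of $\cC$.} By Hironaka's theorem there is a finite composition $\pi:M\to Z$ of blow-ups, along smooth compact centres lying over $\cC$, such that $E=\pi^{-1}(\cC)$ is a divisor with smooth components $E_i$. Choose a K\"ahler form $\omega_M\ge\pi^*\omega$ which is a constant multiple of $\pi^*\omega$ outside a compact set. It has bounded geometry.

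We claim that the class of $\pi^*a$ in $H^\bullet_c(M)$ is a sum of Gysin images from projective manifolds mapping to $E$. By induction it is enough to treat one blow-up and one class $\iota_*x$. Choose a projective manifold $W'$, surjecting onto $W$, on which $\iota$ lifts to a map $\iota'$. The Gysin map $H^\bullet(W')\to H^\bullet(W)$ is surjective; let $x'$ be a preimage of $x$. Then $\pi^*\iota_*x-\iota'_*x'$ lies in $\ker\pi_*$, which is contained in the Gysin image of the exceptional divisor. This proves the claim.

Each of these manifolds maps into some $E_i$. Hence the class of $\pi^*a$ is represented by a current $T=\sum[E_i]\wedge x_i$, with $x_i$ a harmonic form on $E_i$. We have $dT=d^cT=0$.

\smallskip
{\em Step 2: regularization.} For $0<\epsilon\le1$ let $T_\epsilon=f(\epsilon\sqrt\Delta)T$. This is a smooth form, killed by $d$ and $d^c$, and supported within distance $\epsilon$ of $E$. It represents the class of $T$ in $H_c^\bullet(M)$, since $\Delta^{-1}(1-f(\epsilon\sqrt\Delta))$ has finite propagation by the Paley--Wiener theorem. We take $\epsilon=e^{-\ell}$, where $\ell=G^{C'}$ with a large exponent to be fixed below. Put
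$$\tau=d^*\Delta^{-1}\big(f(\epsilon\sqrt\Delta)-f(\sqrt\Delta)\big)T.$$
Then $d\tau=T_\epsilon-T_1$ and $d^c\tau=0$. Since the $E_i$ have real codimension two, the Gaussian bound for the heat kernel gives
$$\|\Pi_{s^2}T\|^2\le C\langle e^{-\Delta/s^2}T,T\rangle\le Cs^2\qquad(s\ge1).$$
Integrating $s^{-2}|f(\epsilon s)-f(s)|^2$ against this spectral measure, one dyadic interval at a time, we obtain
\begin{equation}\label{log}
\|\tau\|^2\le C\ell.
\end{equation}
By the hypothesis on $\cK'$ we can also write
$$T_1=b+d\beta,$$
where $b$ and $\beta$ are smooth with compact support and $b$ vanishes near $\pi^{-1}(\cK')$. We fix these forms in terms of $a$, $\cC$ and $\cK'$ alone.

\smallskip
{\em Step 3: a new K\"ahler metric.} Let $\varphi'$ be equal to $\varphi_R$ on $V$ and to $\max(\varphi_R,-G-1)$ elsewhere. The two definitions agree near $\partial V$, so $dd^c\varphi'\ge-\omega/4$. By Proposition \ref{poles}(2) there is $c>0$, depending only on $\cC$, such that for large $\ell$ and
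$$A:=cR\ell$$
we have $\varphi_R\le-A-2$ within distance $2\epsilon$ of $\cC$. We take $\ell$ so large that $A>G$. Then this neighbourhood of $\cC$ does not meet $\partial V$, so it lies in $V$.

The function $\max(\varphi',-A-2)$ is bounded and Lipschitz. Richberg's regularization \cite[Ch. I, \S5]{De}, performed in charts pulled back from $X\times X$, approximates it within $1$ by a smooth function $\varphi$ with bounded derivatives and $dd^c\varphi\ge-\omega/2$. We regard $\varphi$ as a function on $M$. It satisfies
$$-A-3\le\varphi\le C,\qquad\varphi<-A\text{ near }\supp T_\epsilon,\qquad|\varphi|\le G+C\text{ outside }\pi^{-1}(\cK').$$
We take $\ell$ so large that $A/2>G+C$.

Fix a smooth convex function $\chi$ which vanishes on $(-\infty,-1]$, with $0\le\chi'\le1$ and $\chi''>0$ on $[-3/4,-1/2]$. Fix a smooth function $\zeta_0$ which equals $1$ on $(-\infty,-3/4]$ and $0$ on $[-1/2,\infty)$. Put
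$$\psi=A\chi(\varphi/A),\qquad\zeta=\zeta_0(\varphi/A),\qquad\Omega=\omega_M+dd^c\psi.$$
Then $\Omega\ge\omega_M/2+A^{-1}\chi''(\varphi/A)\,d\varphi\wedge d^c\varphi$. So Section \ref{sec_var} applies, with $m=2n$, and
\begin{equation}\label{dzeta}
|d\zeta|_\Omega^2\le C/A.
\end{equation}
Near $\supp T_\epsilon$ we have $\psi=0$ and $\zeta=1$, while $\zeta=0$ on $\supp b$.

\smallskip
{\em Step 4: a primitive for the new metric.} Outside $\pi^{-1}(\cK')$ the oscillation of $\psi$ is at most $2(G+C)$. The Chern--Levine--Nirenberg inequalities therefore give
\begin{equation}\label{mass}
\int_{\supp b}d\psi\wedge d^c\psi\wedge\Omega^{m-1}\le G^{C'},\qquad\int_{\supp\beta}\Omega^m\le G^{C'},
\end{equation}
{\em with a constant independent of $\ell$}. For the second inequality, take a cutoff function $\varrho\ge0$ equal to $1$ near $\supp\beta\cup\pi^{-1}(\cK')$. For any constant $\psi_0$,
$$\int\varrho\,(\Omega^m-\omega_M^m)=\int(\psi-\psi_0)\,dd^c\varrho\wedge\sum_{i<m}\Omega^i\wedge\omega_M^{m-1-i},$$
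and the last integrand is supported away from $\pi^{-1}(\cK')$.

Since $dd^c\psi\wedge T_\epsilon=0$, we have
$$d(dd^c\psi\wedge\tau)=-dd^c\psi\wedge T_1=-d(dd^c\psi\wedge\beta+d^c\psi\wedge b).$$
Hence $\qn{dd^c\psi\wedge\tau}_t\le\|dd^c\psi\wedge\beta\|_t+\|d^c\psi\wedge b\|_t$. As $\omega_M/2\le\omega_t\le2\Omega$, the first part of (\ref{mass}) gives $\|d^c\psi\wedge b\|_t^2\le G^{C'}$. To bound the other term, let $\theta_i\ge1/2$ be the eigenvalues of $\Omega$ with respect to $\omega_M$. Those of $\omega_t$ are $\nu_i=1-t+t\theta_i$. We have $t\theta_i\le\nu_i\le2\theta_i$ and $|\theta_i-1|\le\theta_i$, so
$$\sum_i\frac{(\theta_i-1)^2}{\nu_i^2}\prod_j\nu_j\le\frac Ct\prod_j\theta_j.$$
In other words $|dd^c\psi|^2_{\omega_t}\,\omega_t^m\le Ct^{-1}\Omega^m$. By the second part of (\ref{mass}), $\|dd^c\psi\wedge\beta\|_t^2\le G^{C'}/t$, and also $\|\beta\|_\Omega^2\le G^{C'}$.

Lemma \ref{convex} and (\ref{log}) now give $\qn\tau_1^2\le C\ell+G^{C'}$, with $C'$ independent of $\ell$. We fix the exponent in the definition of $\ell$ so that $\ell$ exceeds the terms $G^{C'}$ of this step. We obtain an $L^2$ form $\tau_1$ with
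$$d\tau_1=T_\epsilon-T_1,\qquad\|\tau_1\|_\Omega^2+\|\beta\|^2_\Omega\le C\ell.$$

\smallskip
{\em Step 5: conclusion.} We have $d(\tau_1+\beta)=T_\epsilon-b$ and $\zeta(T_\epsilon-b)=T_\epsilon$. Therefore $T_1=a'+d\tau'$, where
$$a'=-d\zeta\wedge(\tau_1+\beta),\qquad\tau'=\zeta(\tau_1+\beta)-\tau_1.$$
By (\ref{dzeta}), $\|a'\|_\Omega^2\le C\ell/A\le C/R$. Both $\|\tau'\|_\Omega$ and $\sup|\psi|$ are at most $G^{C'}$. Lemma \ref{compare} gives, on $(M,\omega_M)$,
$$\|\Pi_\mu T_1\|\le CR^{-1/2}+G^{C'}\mu^{1/4}\qquad(0\le\mu\le1).$$

To return to $Z$, let $\lambda>0$, put $\mu=\sqrt\lambda$, and let $\sigma$ be a form of norm one in the range of $\Pi_\lambda$ on $Z$. By elliptic regularity, $\|\pi^*\sigma\|\le C$ and $\|d\pi^*\sigma\|\le C\sqrt\lambda$. The form $\pi^*a-\Pi_\mu T_1$ has a primitive of norm at most $C\mu^{-1/2}$. Hence
$$\Big|\int_Za\wedge\sigma\Big|=\Big|\int_M\pi^*a\wedge\pi^*\sigma\Big|\le C\|\Pi_\mu T_1\|+C\lambda^{1/4}.$$
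This proves the estimate for $\lambda>0$. The case $\lambda=0$ follows by letting $\lambda$ tend to $0$.
\end{proof}

\subsection{The intersection form}
We use the estimate twice: once with polynomial control of $G$, and once with $\lambda=0$. Recall that closed $L^2$ forms satisfy $\int a\wedge a'=\int\Pi_0a\wedge\Pi_0a'$.

\begin{cor}\label{rate}
Let $a$ be a cycle in $\cA$ with $\Pi_0a=0$. There exist $C,\alpha>0$ such that $\|\Pi_\lambda a\|\le C\lambda^\alpha$ for all $\lambda\ge0$.
\end{cor}
\begin{proof}
The form $a$ pairs to zero with every closed form with compact support. By Poincar\'e duality it is exact on $Z$. Apply Proposition \ref{estimate} with $\cK'=\cK$, $V=V_R$ and $G=R^C$, as Proposition \ref{poles}(3) allows. We get $\|\Pi_\lambda a\|\le CR^{-1/2}+R^{C}\lambda^{1/8}$ for all $R\ge2$. For small $\lambda$, take $R=\lfloor\lambda^{-1/(16C)}\rfloor$.
\end{proof}

\begin{cor}\label{nondeg}
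Let $a$ be a cycle in $\cA$ such that $\int a\wedge a'=0$ for all cycles $a'$ in $\cA$. Then $\Pi_0a=0$.
\end{cor}
\begin{proof}
Let $a$ be a cycle in $\cA(\cC)$ and fix $R\ge2$. Let $B$ be the connected component of the polar set of $\varphi_R$ which contains $\cC$. It lies in $V_R$, so it is admissible. If $\nu:\widetilde B\to B$ is a resolution of singularities, then $\nu^*[a]=0$ by the hypothesis and Poincar\'e duality on $\widetilde B$.

We claim that $[a]$ restricts to zero on $B$. The class $[a]$ is represented by a sum of direct images of harmonic forms. Applying $f(\sqrt\Delta)$, we represent it by a sum of smooth closed forms $a^{p,q}$ of pure type. Each $\nu^*a^{p,q}$ is exact, by the Hodge decomposition on $\widetilde B$. We now use the mixed Hodge structure on $H^{p+q}(B)$, for which $\ker\nu^*=W_{p+q-1}$ \cite[\S8.2]{Del74}. Let $B_\bullet\to B$ be a simplicial resolution by smooth projective varieties. The pullback of $a^{p,q}$ to $B_0$ is a cocycle of type $(p,q)$ in the total de Rham complex of $B_\bullet$. So the class of $a^{p,q}$ on $B$ lies in $F^p\cap\overline F^q\cap W_{p+q-1}$, which is zero. This proves the claim.

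It follows that $a$ is exact near $B$. Choose a small relatively compact neighbourhood $V$ of $B$ whose boundary does not meet the polar set. Proposition \ref{estimate}, with $\cK'=\overline V$, $G$ large and $\lambda=0$, gives $\|\Pi_0a\|\le CR^{-1/2}$. The constant does not depend on $R$ or $V$, so $\Pi_0a=0$.
\end{proof}

\begin{cor}\label{stable}
The space $\Pi_0\cA$ of harmonic parts of cycles in $\cA$ is stable under the operator $\Lambda$ of $(Z,\omega)$.
\end{cor}
\begin{proof}
This space is finite dimensional, graded and stable under $L$. By Corollary \ref{nondeg} the intersection form is nondegenerate on it. Its orthogonal for this form is therefore a graded $L$-stable complement in the space of $L^2$ harmonic forms. The corresponding projector commutes with $L$ and with the grading. Hence it preserves the Lefschetz decomposition and commutes with $\Lambda$.
\end{proof}

\section{The spectrum near zero}\label{sec_spec}

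\subsection{Proof of Theorem \ref{lambda}}
An $L^2$ form $\kappa$ of even degree on $Z$ is the kernel of a $\Gamma$-equivariant operator $T_\kappa$ on $\wX$, defined on test forms by
$$\int_{\wX}T_\kappa\sigma\wedge\sigma'=\int_{\wX\times\wX}\kappa(x,y)\wedge\sigma(x)\wedge\sigma'(y).$$
Its Hilbert--Schmidt norm $\|T_\kappa\|_2=(\Tr_\Gamma T_\kappa^*T_\kappa)^{1/2}$ is equal to $\|\kappa\|$. If $\kappa$ is smooth and closed with compact support, then $T_\kappa$ is bounded, has finite propagation and commutes with $d$. We have
$$T_{\omega_1\wedge\kappa}=T_\kappa L,\qquad T_{\omega_2\wedge\kappa}=LT_\kappa,\qquad T_{\Lambda\kappa}=T_\kappa\Lambda+\Lambda T_\kappa,$$
where the last formula follows from the first two by taking adjoints. The Laplacian of $Z$ is the sum of the Laplacians in the two variables, so
\begin{equation}\label{kernel}
T_{\Pi_0\kappa}=\Pi_0T_\kappa\Pi_0,\qquad\|\Pi_\lambda T_\kappa\Pi_\lambda\|_2\le\|\Pi_{2\lambda}\kappa\|.
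\end{equation}

Let $\delta$ be the kernel of the operator $f(\sqrt\Delta)$ on $\wX$. We have $1-f(\sqrt\Delta)=dh+hd$, where $h=d^*\Delta^{-1}(1-f(\sqrt\Delta))$ has finite propagation. So $\delta$ represents the class of $\Dg$ in $H^\bullet_c(Z)$, and it is a cycle in $\cA$. By Corollary \ref{stable} there is a cycle $c$ in $\cA$, of degree $2n-2$, with $\Pi_0c=\frac12\Lambda\Pi_0\delta$. Since $T_{\Pi_0\delta}=\Pi_0$, we obtain
$$\Pi_0T_c\Pi_0=\Lambda\Pi_0.$$
This is the assertion of the theorem.\hfill$\qed$

\subsection{Proof of Theorem \ref{main}}
Consider the Hilbert--Schmidt operator
$$Y:=T_c-\Lambda f(\sqrt\Delta).$$
It has degree $-2$ and finite propagation, and $\Pi_0Y\Pi_0=0$. Write $H=[L,\Lambda]$, which acts by $k-n$ on $k$-forms.

\begin{lem}\label{Ysmall}
There exist $C,\alpha>0$ such that $\|\Pi_\lambda Y\Pi_\lambda\|_2\le C\lambda^\alpha$ for all $\lambda\ge0$.
\end{lem}
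\begin{proof}
The form $a=(\omega_2-\omega_1)^2\wedge c+2\omega_2\wedge\delta$ is a cycle in $\cA$. Since $[L,H]=-2L$, we have $T_a=[L,[L,Y]]$. By (\ref{kernel}), $\Pi_0a=0$. Corollary \ref{rate} and (\ref{kernel}) then give
$$\big\|[L,[L,\Pi_\lambda Y\Pi_\lambda]]\big\|_2\le C\lambda^\alpha.$$
The triple $(L,H,\Lambda)$ acts by commutators on Hilbert--Schmidt operators, and $\mathrm{ad}\,\Lambda$ is the adjoint of $\mathrm{ad}\,L$. The weights are bounded, so this is an orthogonal sum of finitely many isotypic representations of $\mathfrak{sl}_2$. Hence $(\mathrm{ad}\,L)^2$ is bounded below on the space of weight $-2$, which contains $\Pi_\lambda Y\Pi_\lambda$.
\end{proof}

The operators $T_c$ and $Y$ descend to $X'=\wX/\Gamma'$ for every normal subgroup $\Gamma'$ of finite index. On $X'$ we divide the trace by $[\Gamma:\Gamma']$, and define $\|\cdot\|_2$ and the spectral density functions accordingly.

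\begin{lem}\label{trace}
On $\wX$, and on every such $X'$, we have
$$F_k(\lambda)-F_k(0)\le C\|\Pi_\lambda Y\Pi_\lambda\|_2^2\qquad(0\le\lambda\le1),$$
where $C$ depends only on $n$.
\end{lem}
\begin{proof}
Let $0<\epsilon<\lambda$. Let $P$ be the projector onto the coexact $k$-forms with spectrum in $[\epsilon,\lambda]$, and $P'$ the projector onto the exact $(k+1)$-forms with spectrum in $[\epsilon,\lambda]$. Then $P'd=dP$, and $d$ is a bounded invertible map between their ranges. Consequently $\Tr(PSP)=\Tr(P'SP')$ for every bounded equivariant operator $S$ which commutes with $d$.

We apply this to $f(\sqrt\Delta)$ and to $[L,T_c]=Hf(\sqrt\Delta)+[L,Y]$. The values of $H$ on the two ranges differ by one, so
$$\Tr\big(Pf(\sqrt\Delta)P\big)=\Tr\big(P[L,Y]P\big)-\Tr\big(P'[L,Y]P'\big).$$
The left side is at least $\frac12\Tr P$. By Cauchy--Schwarz the right side is at most $C(\Tr P)^{1/2}\|\Pi_\lambda Y\Pi_\lambda\|_2$. Hence $\Tr P=\Tr P'\le C\|\Pi_\lambda Y\Pi_\lambda\|_2^2$. Let $\epsilon$ tend to $0$ and add the contributions of exact and coexact $k$-forms.
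\end{proof}

Theorem \ref{main} follows from Lemmas \ref{Ysmall} and \ref{trace}.\hfill$\qed$

\subsection{Proof of Theorem \ref{approx}}
Choose $\alpha\in(0,1]$ for which Theorem \ref{main} and Lemma \ref{Ysmall} hold. Write $f_s=f(s\sqrt\Delta)$, and let $\Tr^{p,q}$ denote the trace on $(p,q)$-forms. By bounded geometry, the spectral density functions of $\wX$ and of all the $X'$ are at most $C(1+\lambda)^n$. Splitting the spectrum at $\lambda=1/s$ and using the rapid decay of $f$, we get on $\wX$
\begin{equation}\label{local}
\big|\Tr^{p,q}f_s^2-h^{p,q}_{(2)}\big|\le Cs^{-\alpha},\qquad\|f_sYf_s\|_2\le Cs^{-\alpha}\qquad(s\ge1).
\end{equation}

We may assume that $r$ is large. Since $\Gamma'$ is normal, its nontrivial elements move every point of $\wX$ by at least $r/C$. The two operators in (\ref{local}) have propagation at most $2s+C$. So for $1\le s\le\sqrt r$ their traces and Hilbert--Schmidt norms are the same on $X'=\wX/\Gamma'$ as on $\wX$, and (\ref{local}) holds on $X'$.

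From now on we work on $X'$ and take $s=r^{1/4}$. Since $f_s\ge1/2$ on the range of $\Pi_{1/s^2}$, we have $\|\Pi_{1/s^2}Y\Pi_{1/s^2}\|_2\le Cs^{-\alpha}$. By Lemma \ref{trace}, the normalized number of eigenvalues in $(0,1/s^2]$ is at most $Cs^{-2\alpha}$. The eigenvalues larger than $1/s^2$ contribute $O(1/s)$ to the trace of $f_{s^2}^2$. Therefore
$$\Big|\Tr^{p,q}f_{s^2}^2-\frac{h^{p,q}(X')}{[\Gamma:\Gamma']}\Big|\le Cs^{-\alpha}.$$
Together with the first inequality of (\ref{local}) for $s^2=\sqrt r$, this proves the theorem with exponent $\alpha/4$.\hfill$\qed$

\end{document}
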